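\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H^{n-1}}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spt}{spt}

\title{Stable equilibria of grain growth:\\ classification of local minimizers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
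\noindent We classify the local minimizers of the interfacial area among partitions of a flat torus. In every dimension and for any number of phases, they are exactly the cylinders over planar minimal networks. No regularity is assumed.\\
We extend the result to $\R^n$: every local minimizer is close to such a cylinder outside a set of density zero. Hence the planar honeycomb has no analogue in dimension $n\ge3$, where no foam with uniformly bounded grains is a local minimizer.\\
In three-dimensional tori every other equilibrium obeying Plateau's laws is linearly unstable. In dimension four we exhibit a linearly stable foam whose area can be lowered only by changing its topology.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{partition} of a flat torus, or of $\R^n$, is a family $E=(E_1,\dots,E_N)$ of sets of locally finite perimeter, called \emph{phases}, which fill the space without overlapping. Its \emph{area} $P(E)$ is the total measure of the interfaces between different phases, and its \emph{grains} are the connected components of the phases. We call $E$ a \emph{local minimizer} if no perturbation that is small in $L^1$ lowers the area, see Definition~\ref{def:min}. Volumes are not prescribed, and perturbations may change the topology. We call $E$ \emph{columnar} if its interface is $\Gamma\times\R^{n-2}$, where $\Gamma$ is a planar minimal network, that is, a network of straight edges meeting in threes at angles of $\frac23\pi$, see Definition~\ref{def:plateau}.

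The gradient flow of $P$ is the multiphase mean curvature flow, the standard model of grain growth \cite{Mul}. In the plane it is the motion by curvature of networks. Pluda and Pozzetta \cite{PP} proved that every minimal network with fixed endpoints is stable: a flow starting nearby converges to a minimal network of the same length. Their proof combines a \L ojasiewicz--Simon inequality with the fact that every minimal network is a local minimizer. Local minimality is also necessary for this kind of stability, since the area does not increase along the flow.

In higher dimensions the interfaces of an equilibrium may be curved, as in Kelvin's foam, and their singularities are far more varied. In this paper we determine which equilibria are local minimizers. The first main result says that the planar ones are the only ones.

\begin{teo}[cf.\ Theorem~\ref{thm:torus}]\label{thm:A}
Let $n\ge2$. A partition of a flat $n$-dimensional torus is a local minimizer of the area if and only if it is columnar.
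\end{teo}

Thus a local minimizer consists of a single grain, of parallel slabs, or of parallel hexagonal columns. It follows that any partition can be brought to one of these states by arbitrarily small steps that never increase the area, see Remark~\ref{rem:chain}.

Periodicity is not essential. In $\R^n$ we test minimality against compactly supported perturbations that are uniformly small in unit balls. There are then non-columnar local minimizers, such as the tetrahedral cone, but their non-columnar part is negligible at large scales. We say that $S\subset\R^n$ has \emph{density zero} if $\sup_z|S\cap B_R(z)|=o(R^n)$ as $R\to\infty$.

\begin{teo}[cf.\ Theorems~\ref{thm:random} and~\ref{thm:density}]\label{thm:B}
A random local minimizer in $\R^n$ with translation-invariant law is almost surely columnar. If $n\ge3$ and $E$ is any local minimizer in $\R^n$, then for every $D>0$ the union of the grains of diameter at most $D$ has density zero.
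\end{teo}

The last statement fails for $n=2$, where the regular honeycomb is a local minimizer (Proposition~\ref{prop:converse}). So a locally minimizing foam with uniformly bounded grains exists in the plane and in no higher dimension.

The proofs have three steps. First, we sum the second variation over a family of deformations, one for each phase. The terms at the triple junctions cancel, and we obtain the scalar inequality $\int|A|^2\varphi^2\le\int|\nabla\varphi|^2$ on the whole interface. On a torus it forces the interface to be flat. Second, a flat interface is the set of corners of a piecewise affine convex function, whose subdifferentials are polytopes with unit edges. If one of them is not a simplex, we lower the area by moving a single grain and creating new interfaces. Third, if they are all regular simplices, an angle count shows that the function depends on at most two variables.

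The second step is not needed in dimension three, but it cannot be avoided in general. Our last result makes this precise.

\begin{teo}[cf.\ Theorems~\ref{thm:torus} and~\ref{thm:example}]\label{thm:C}
In a flat three-dimensional torus, every non-columnar equilibrium obeying Plateau's laws has a deformation with negative second variation. In dimension four, the honeycomb of regular $24$-cells has nonnegative second variation and minimizes the area in all small balls, but it is not a local minimizer.
\end{teo}

The first part applies to Kelvin's foam \cite{KS}, on any torus in which no cell is adjacent to itself. All our results concern equal surface tensions, and they are statements about the energy. They rule out stability in the sense of \cite{PP}, but we do not prove that the flow leaves a fixed neighborhood of a non-columnar equilibrium. Nor do we list all local minimizers in $\R^n$.

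\medskip
Several ingredients come from earlier work. The deformations in the first step are the inward fields of Milman and Neeman \cite{MN}, from whom we also take the idea of summing over a family of variations. They proved that stable Gaussian clusters with at most $n+1$ cells are flat and have convex cells. In $\R^3$, Wang \cite{Wan} proved that orientable stable Plateau surfaces with quadratic area growth are flat. These are the closest results we know, and Section~\ref{sec:stab} is an adaptation of them. The convex function of the second step is the classical lifting of a cell complex, see \cite{Aur}. For planar domains, the local minimality of minimal networks was proved by paired calibrations \cite{LM} in \cite{PP2} and, in the $L^1$ topology, by Fischer, Hensel, Laux and Simon \cite{FHLS}, who also proved the converse. Section~\ref{sec:converse} combines such calibrations with a penalization in the spirit of \cite{AFM}.

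We also mention Kusner's lower bound on the average number of faces in an equal-pressure foam \cite{Kus}, which rests on the angle mismatch used in our third step. For the growth law of a grain in higher dimensions see \cite{MS}, and for global weak solutions of the flow see \cite{KT}.

\bigskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} contains the definitions and the results we quote. In Section~\ref{sec:stab} we prove the stability inequality, and in Section~\ref{sec:flat} we study flat partitions. Section~\ref{sec:converse} shows that periodic columnar partitions are local minimizers. The classification is completed in Section~\ref{sec:class}, and the four-dimensional example is in Section~\ref{sec:example}. Appendix~\ref{sec:tools} contains two standard lemmas.

\section{Preliminaries}\label{sec:prelim}

\subsection{Partitions}

Let $n\ge2$ and $M=\R^n/\Lambda$, where $\Lambda$ is either a lattice of rank $n$ or $\{0\}$. We identify objects on $M$ with their periodic lifts to $\R^n$. A partition $E=(E_1,\dots,E_N)$ of $M$ consists of sets of locally finite perimeter, possibly empty, which are disjoint and cover $M$ up to null sets. We refer to \cite{Mag} for the basic theory, and set
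\[
P(E;U)=\sum_{i<j}\cH(\partial^*E_i\cap\partial^*E_j\cap U),\qquad
d(E,F;U)=\sum_i|(E_i\triangle F_i)\cap U|.
\]
We omit $U$ when $U=M$. On $\partial^*E_i\cap\partial^*E_j$ we write $\nu_{ij}$ for the unit normal pointing into $E_j$, or $\nu$ when the orientation is irrelevant. We shall use the matrix-valued measure
\[
\Theta=\Theta_E=\nu\otimes\nu\;P(E;\cdot).
\]
We also set $q_i=e_i/\sqrt2\in\R^N$, so that $|q_i-q_j|=1$ for $i\ne j$.

\begin{defn}\label{def:min}
Let $U\subset M$ be open with compact closure. A \emph{competitor} for $E$ in $U$ is a partition $F$ equal to $E$ outside a compact subset of $U$. We say that $E$ is \emph{minimizing in $U$} if $P(E;U)\le P(F;U)$ for all competitors. We say that $E$ is a \emph{$\delta$-minimizer} if this inequality holds for every $U$ and every competitor such that
\[
\sup_{x\in M}d(E,F;B_1(x))<\delta .
\]
A \emph{local minimizer} is a $\delta$-minimizer for some $\delta>0$.
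\end{defn}

On a torus this is the usual local minimality in $L^1$. The lift of a $\delta$-minimizer is minimizing in every ball of some radius $r_0=r_0(\delta,M)$.

\begin{defn}\label{def:plateau}
Let $E$ be a partition with open phases and \emph{interface} $\Sigma=M\setminus\bigcup_iE_i$. From now on its \emph{grains} are the components of the lifted phases. We call $E$ a \emph{Plateau partition} if the following hold.
\begin{enumerate}
\item[(P1)] Every compact subset of $\R^n$ meets finitely many grains.
\item[(P2)] There is $C$ such that $\cH(\Sigma\cap B_r(x))\le Cr^{n-1}$ for all $x$ and all $r\le1$.
\item[(P3)] $\Sigma$ is a disjoint union $\Sigma_1\cup\Sigma_2\cup\Sigma_3\cup\Sigma_4$, with $\Sigma_1$ dense in $\Sigma$, where:
\begin{itemize}
\item near a point of $\Sigma_1$, $\Sigma$ is a smooth minimal hypersurface separating two different phases;
\item near a point of $\Sigma_2$, $\Sigma$ consists of three sheets of $\Sigma_1$, smooth up to their common boundary $\Sigma_2$, where they meet at angles of $\frac23\pi$;
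\item near a point of $\Sigma_3$, a $C^1$ diffeomorphism maps $\Sigma$ to $\mathbf T\times\R^{n-3}$ and $\Sigma_3$ to $\{0\}\times\R^{n-3}$, where $\mathbf T\subset\R^3$ is the cone over the edges of a regular tetrahedron;
\item $\Sigma_4$ is closed and $\mathcal H^{n-3}(\Sigma_4)=0$.
\end{itemize}
\end{enumerate}
Here $\Sigma_4=\emptyset$ if $n\le3$, and $\Sigma_3=\emptyset$ if $n=2$. We write $Z$ for the closed set $\Sigma_3\cup\Sigma_4$, and $A=D\nu$ for the shape operator of $\Sigma_1$.

A Plateau partition is \emph{flat} if $A=0$. It is \emph{columnar} if, in suitable orthonormal coordinates, its lifted interface is $\Gamma\times\R^{n-2}$. Here $\Gamma\subset\R^2$ is a locally finite, possibly empty, network of segments, half-lines and lines, all of whose vertices are triple junctions with angles $\frac23\pi$.
\end{defn}

\subsection{Regularity and compactness}

\begin{teo}[Regularity]\label{thm:reg}
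Let $E$ be a partition of $\R^n$ that is minimizing in every ball of radius $r_0$. Then, up to null sets, $E$ is a Plateau partition. Moreover every grain $G$ satisfies
\begin{equation}\label{eq:dens}
|G\cap B_r(x)|\ge cr^n\qquad\text{for }x\in\overline G,\ r\le1 .
\end{equation}
The constants in \eqref{eq:dens} and {\rm(P2)} depend only on $n,N,r_0$.
\end{teo}

\begin{proof}
Filling a ball with one phase gives $P(E;B_r(x))\le Cr^{n-1}$. Replace $E_i$ by the complement of the supports of the other phases, so that $\Sigma$ is the set of points lying in at least two supports. Lemma~\ref{lem:density} and the relative isoperimetric inequality give $P(E;B_r(x))\ge cr^{n-1}$ for $x\in\Sigma$. Hence $P(E;\cdot)=\cH\llcorner\Sigma$, the phases have changed by null sets, and (P2) holds.

Let $G\subset E_i$ be a grain, and regard it as a new phase. The resulting partition has the same area as $E$. It is minimizing in the same balls, because merging two phases of a competitor does not increase its area. Lemma~\ref{lem:density}, applied with $N+1$ phases, gives \eqref{eq:dens} and hence (P1).

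Finally, $\Sigma$ is stationary and $(\mathbf M,0,r_0)$-minimal in the sense of Almgren \cite{Alm}, and it is a finite union of boundaries. For such sets, (P3) is the structure theorem of Colombo, Edelen and Spolaor \cite[Theorem 1.3, Remark 1.4 and Section 3]{CES}, which builds on \cite{All,Tay,Sim,NV,KNS}; see also \cite{MN}. It is stated there for minimizing clusters, where the same properties hold with error terms caused by the volume constraints.
\end{proof}

\begin{lemma}\label{lem:compact}
The set $\X_\delta$ of $\delta$-minimizers in $\R^n$ with $N$ phases is compact in $L^1_{\rm loc}$. If $E^k\to E$ in $\X_\delta$, then:
\begin{enumerate}
\item[(i)] $\Theta_{E^k}\to\Theta_E$ weakly as measures;
\item[(ii)] a compact set disjoint from $\Sigma(E)$ is disjoint from $\Sigma(E^k)$ for large $k$;
\item[(iii)] $\int_{\Sigma_1(E)\cap B_1}|A|^2\le\liminf_k\int_{\Sigma_1(E^k)\cap B_1}|A|^2$.
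\end{enumerate}
\end{lemma}

\begin{proof}
Precompactness follows from (P2). Let $E^k\to E$ with $E^k\in\X_\delta$, and let $F$ be a competitor for $E$ in $B_R$ with $\sup_xd(E,F;B_1(x))<\delta$. Along a subsequence, for almost every $\rho>R$, the part of $\partial B_\rho$ where $E^k$ and $E$ differ has area tending to zero. For large $k$ we may compare $E^k$ with the partition equal to $F$ in $B_\rho$ and to $E^k$ outside. This gives
\[
P(E;B_\rho)\le\liminf_kP(E^k;B_\rho)\le\limsup_kP(E^k;B_\rho)\le P(F;B_\rho).
\]
So $E\in\X_\delta$, and the choice $F=E$ shows that the area measures converge. Now (i) is Reshetnyak's continuity theorem for the functions $\sum_iq_i\mathbf 1_{E^k_i}$, and (ii) follows from \eqref{eq:dens}. By Allard's theorem \cite{All} the interfaces converge smoothly near each point of $\Sigma_1(E)$, which gives (iii).
\end{proof}

\subsection{Polytopes with regular facets}

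\begin{teo}[G.~Blind and R.~Blind \cite{Bli,BB}]\label{thm:blind}
Let $Q$ be a convex polytope of dimension $d\ge4$ whose facets are regular simplices with unit edges. Then $Q$ is a regular simplex, a regular cross-polytope, a bipyramid over a regular simplex or, if $d=4$, the regular $600$-cell or the bipyramid over a regular icosahedron.
\end{teo}

\begin{rem}\label{rem:diag}
Each of these polytopes other than the simplex has a pair of non-adjacent vertices. Their distance is $\sqrt2$ in the cross-polytope and $\sqrt{2(d+1)/d}$ in the bipyramid over a simplex. In the $600$-cell and in the icosahedron it is at least $(1+\sqrt5)/2$. So non-adjacent vertices are at distance greater than $1$, with one exception: the two apexes of the icosahedral bipyramid.
\end{rem}

\section{A stability inequality for Plateau partitions}\label{sec:stab}

\subsection{Second variation}

Let $E$ be a Plateau partition. A Lipschitz vector field $X$ on $M$ is \emph{admissible} if it has compact support in $M\setminus Z$ and is smooth on each sheet up to $\Sigma_2$. The first variation of the area of $({\rm id}+tX)(\Sigma)$ vanishes, because the sheets are minimal and meet at equal angles. We denote the second derivative at $t=0$ by $\delta^2P(X)$, and call $E$ \emph{stable} if $\delta^2P(X)\ge0$ for all admissible $X$. Since ${\rm id}+tX$ is bi-Lipschitz for small $t$, local minimizers are stable.

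Along $\Sigma_2$, let $\nu_a$ and $\eta_a$, $a=1,2,3$, be unit normals and outer conormals of the three sheets, so that $\eta_1+\eta_2+\eta_3=0$. Let $\mathbf k$ be the mean curvature vector of $\Sigma_2$ in $\R^n$.

\begin{lemma}\label{lem:second}
Let $X$ be admissible and orthogonal to $\Sigma_2$ along $\Sigma_2$, and put $u=X\cdot\nu$. Then
\begin{equation}\label{eq:second}
\delta^2P(X)=\int_{\Sigma_1}\big(|\nabla^\Sigma u|^2-|A|^2u^2\big)
-\int_{\Sigma_2}\sum_{a=1}^3\Big((X\cdot\eta_a)^2\,\mathbf k\cdot\eta_a+2(X\cdot\nu_a)(X\cdot\eta_a)\,\mathbf k\cdot\nu_a\Big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\nabla$ and $\dv$ are intrinsic to a sheet. Write $X=Y+u\nu$ with $Y$ tangential. The derivative of $X$ along the sheet has tangential part $\nabla Y+uA$ and normal part $\nabla u-AY$. Since $\tr A=0$, the second derivative of the Jacobian of ${\rm id}+tX$ is
\[
(\dv Y)^2+|\nabla u-AY|^2-\tr\big((\nabla Y+uA)^2\big).
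\]
The Gauss and Codazzi equations give ${\rm Ric}(Y,Y)=-|AY|^2$ and $\dv A=0$. Hence
\begin{align*}
\dv\big(Y\dv Y-\nabla_YY\big)&=(\dv Y)^2-\tr\big((\nabla Y)^2\big)+|AY|^2,\\
\dv(uAY)&=\nabla u\cdot AY+u\tr(A\nabla Y).
\end{align*}
So the second derivative of the Jacobian equals $|\nabla u|^2-|A|^2u^2+\dv W$, where
\[
W=Y\dv Y-\nabla_YY-2uAY .
\]
Along $\Sigma_2$ we have $Y=f\eta$ with $f=X\cdot\eta$. Moreover $\dv_{\Sigma_2}\eta=-\mathbf k\cdot\eta$ and, since $\tr A=0$, $A\eta\cdot\eta=-\dv_{\Sigma_2}\nu=\mathbf k\cdot\nu$. Therefore
\[
W\cdot\eta=f\dv_{\Sigma_2}(f\eta)-2uf\,A\eta\cdot\eta=-f^2\,\mathbf k\cdot\eta-2uf\,\mathbf k\cdot\nu ,
\]
and the divergence theorem gives \eqref{eq:second}.
\end{proof}

\subsection{Summing over the phases}

\begin{prop}\label{prop:stab}
If $E$ is a stable Plateau partition, then
\begin{equation}\label{eq:stab}
\int_{\Sigma_1}|A|^2\varphi^2\le\int_\Sigma|\nabla\varphi|^2\qquad\text{for all }\varphi\in C^\infty_c(M).
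\end{equation}
\end{prop}

\begin{proof}
We first construct a continuous field of linear maps $J(x):\R^n\to\R^N$ on $\Sigma\setminus Z$, smooth on each sheet up to $\Sigma_2$, such that
\begin{equation}\label{eq:J}
J\nu_{ij}=q_j-q_i .
\end{equation}
At a point of $\Sigma_2$ three different phases $i,j,l$ meet. Both $(\nu_{ij},\nu_{jl},\nu_{li})$ and $(q_j-q_i,\,q_l-q_j,\,q_i-q_l)$ are triples of unit vectors with zero sum. So \eqref{eq:J} defines an isometric embedding of the normal plane of $\Sigma_2$ into $\R^N$. We let $J$ vanish on the tangent space of $\Sigma_2$. On a sheet, \eqref{eq:J} prescribes $J$ only on the normal vector. The restriction of $J$ to tangent vectors is a smooth $\R^N$-valued one-form given along the boundary, and we extend it to the sheet by a partition of unity.

Let $\varphi\in C_c^\infty(M\setminus Z)$ and put $X^\alpha=\varphi J^Te_\alpha$ for $\alpha=1,\dots,N$. These fields are Lipschitz on $\Sigma$, so they extend to admissible fields. They are orthogonal to $\Sigma_2$ along $\Sigma_2$. By \eqref{eq:J} their normal components are $u^\alpha=\varphi\,(q_j-q_i)\cdot e_\alpha$, so that
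\[
\sum_\alpha(u^\alpha)^2=\varphi^2,\qquad\sum_\alpha|\nabla^\Sigma u^\alpha|^2=|\nabla^\Sigma\varphi|^2 .
\]
Along $\Sigma_2$, since $J$ is isometric on the normal plane,
\[
\sum_\alpha(X^\alpha\cdot\eta_a)^2=\varphi^2|J\eta_a|^2=\varphi^2,\qquad
\sum_\alpha(X^\alpha\cdot\nu_a)(X^\alpha\cdot\eta_a)=\varphi^2J\nu_a\cdot J\eta_a=0 .
\]
The junction terms in \eqref{eq:second} therefore add up to $\varphi^2\,\mathbf k\cdot(\eta_1+\eta_2+\eta_3)=0$, and
\[
0\le\sum_\alpha\delta^2P(X^\alpha)=\int_{\Sigma_1}\big(|\nabla^\Sigma\varphi|^2-|A|^2\varphi^2\big).
\]
For general $\varphi$, apply this to $\varphi(1-\zeta_k)$, with $\zeta_k$ given by Lemma~\ref{lem:cap}, and use Fatou's lemma.
\end{proof}

Since we sum before removing the cut-off, no information on the curvature near $Z$ is needed.

\section{Flat partitions}\label{sec:flat}

\subsection{The convex potential}

\begin{prop}\label{prop:pot}
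Let $E$ be a flat Plateau partition of $\R^n$. Then there is a convex function $\Psi:\R^n\to\R$ with $D^2\Psi=\Theta$, and the following hold.
\begin{enumerate}
\item[(i)] On each grain $G$, $\Psi$ equals an affine function $\ell_G$, and $\overline G=\{\Psi=\ell_G\}$. The slopes $p_G=\nabla\ell_G$ of different grains are different.
\item[(ii)] The vertices of the polytope $Q(x)=\conv\{p_G:x\in\overline G\}$ are exactly these slopes, and every face of $Q(x)$ equals $Q(x')$ for some $x'$.
\item[(iii)] Every edge of $Q(x)$ has length $1$ and joins the slopes of grains of different phases.
\item[(iv)] If $\dim Q(x)\le3$, then $Q(x)$ is a simplex.
\end{enumerate}
\end{prop}

\begin{proof}
Near a point outside $Z$ there is a vector field $p$, constant on each phase, whose jump from $E_i$ to $E_j$ is $\nu_{ij}$. Indeed the normals are locally constant, and $\nu_{ij}+\nu_{jl}+\nu_{li}=0$ at a triple junction. Then $Dp=\Theta$, so
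\[
\int\partial_c\psi\,d\Theta_{ab}=\int\partial_b\psi\,d\Theta_{ac}
\]
for $\psi\in C_c^\infty(\R^n\setminus Z)$. By Lemma~\ref{lem:cap} this holds for all $\psi\in C_c^\infty(\R^n)$. The matrix $\Theta$ is symmetric, so two applications of the Poincar\'e lemma give a distribution $\Psi$ with $D^2\Psi=\Theta$. As $\Theta\ge0$, $\Psi$ is a convex function.

Clearly $\Psi$ is affine on each grain, and $\ell_G\le\Psi$. The set $\{\Psi=\ell_G\}$ is closed and convex. Its interior contains $G$ and misses $\spt\Theta=\Sigma$, so it equals $G$. Two supporting affine functions with the same slope coincide. This proves (i).

By (P1), for small $y$ we have
\begin{equation}\label{eq:cone}
\Psi(x+y)=\Psi(x)+\max_{v\in Q(x)}v\cdot y .
\end{equation}
Thus near $x$ the grains are the open normal cones at the vertices of $Q(x)$, and $Q(x+y)$ is the face of $Q(x)$ exposed by $y$. This proves (ii).

If $\dim Q(x)=d$, then $Q$ is constant on an $(n-d)$-dimensional disc through $x$. For $d=1$ this disc meets $\Sigma_1$, where $\nabla\Psi$ jumps by $\nu$. Together with (ii), this gives (iii). For $d=2$ the disc is not contained in $Z$, and for $d=3$ it is not contained in $\Sigma_4$. In both cases it contains a point where at most $d+1$ grains meet, which gives (iv).
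\end{proof}

If $E$ is invariant under a translation $\lambda$, then $\Psi(\cdot+\lambda)-\Psi$ is affine. Hence
\begin{equation}\label{eq:equiv}
(\ell_{G+\lambda}-\Psi)(x+\lambda)=(\ell_G-\Psi)(x).
\end{equation}

\begin{lemma}\label{lem:split}
Let $E$ be a flat Plateau partition of $\R^n$, and let $B$ be a positive semidefinite matrix of rank $k$. Assume that:
\begin{enumerate}
\item[(a)] for some $R_j\to\infty$ we have $R_j^{-n}\int f(x/R_j)\,d\Theta\to B\int f\,dx$ for all $f\in C_c(\R^n)$;
\item[(b)] $\Theta e=0$ for all $e\in\ker B$.
\end{enumerate}
Then $E=E'\times\ker B$, where $E'$ is a partition of $(\ker B)^\perp\cong\R^k$ with bounded grains. If every $Q(x)$ is a simplex, then $k\le2$. If $k\le 2$, then $E$ is columnar.
\end{lemma}

\begin{proof}
Subtracting an affine function, assume $\Psi\ge0=\Psi(0)$. For $e\in\ker B$, the derivative $\partial_e\Psi$ is constant by (b), and it vanishes since $\Psi\ge0$. So $\Psi$ and the grains are invariant along $\ker B$.

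By (P2) the measure $\Delta\Psi=\cH\llcorner\Sigma$ gives mass at most $C(\rho^{n-1}+\rho^n)$ to $B_\rho$. Hence the mean of $\Psi$ on $\partial B_r$ is at most $C(r+r^2)$. The nonnegative convex functions $R_j^{-2}\Psi(R_j\,\cdot)$ are therefore locally bounded, and a subsequence converges locally uniformly. The limit is nonnegative, vanishes at $0$, and has Hessian $B$ by (a). So it is $\frac12x\cdot Bx$. If a grain contains a ray with direction $e$, then $\Psi$ is affine along the ray, which forces $e\cdot Be=0$. As the grains are convex, those of $E'$ are bounded.

Suppose that $k\ge3$ and that every $Q(x)$ is a simplex, necessarily regular. The closure of a grain of $E'$ is a polytope; consider one of its two-dimensional faces. At a vertex $x$ of this polygon, $Q(x)$ has dimension $k$. By \eqref{eq:cone}, the two sides issuing from $x$ point along the outer normals of two facets of $Q(x)$. These form the angle $\arccos(-1/k)$, so all exterior angles of the polygon equal $\arccos(1/k)$. If the polygon has $m$ sides, then
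\[
\cos(2\pi/m)=1/k\in(0,\tfrac13].
\]
This is impossible: the left side is at most $0$ for $m=3,4$, irrational for $m=5$, and at least $\frac12$ for $m\ge6$.

Finally, if $k\le2$, each $Q(x)$ is a point, a segment or an equilateral triangle. Then $E$ is columnar by \eqref{eq:cone}.
\end{proof}

\subsection{Moving a grain}

We now use local minimality against changes of topology. When one of the functions $\ell_G$ is shifted, the area weighted by the jump of the gradient does not change. The true area is then smaller as soon as a new interface appears across which the jump exceeds $1$.

\begin{prop}\label{prop:simplex}
Let $E$ be a flat local minimizer in $M$. Assume that $M$ is a torus or that all grains are bounded. Then every $Q(x)$ is a simplex.
\end{prop}

\begin{proof}
Suppose not, and let $d$ be the least dimension of a polytope $Q(x)$ that is not a simplex. By Proposition~\ref{prop:pot}, $d\ge4$ and Theorem~\ref{thm:blind} applies to every $Q(x)$ of dimension $d$.

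\medskip
\emph{Step 1: the competitors.} Fix a grain $G_0$, to be chosen later. Put $a_G=1$ if $G$ is a $\Lambda$-translate of $G_0$, and $a_G=0$ otherwise. For a slope $v=p_G$ write $a_v=a_G$, and call $v$ \emph{marked} if $a_v=1$. Marked slopes belong to grains of the same phase, so no edge of any $Q(x)$ joins two of them. For $t\in\R$ set
\[
\Psi_t(x)=\max\{\ell_G(x)+ta_G:\ \dist(x,G)\le1\}.
\]
Only finitely many grains lie within distance $2$ of a point $x$, and $\ell_G(x)<\Psi(x)$ unless $x\in\overline G$. So there is a ball $V_x$ centered at $x$ such that, for all small $|t|$,
\begin{equation}\label{eq:local}
\Psi_t(x+y)=\Psi(x)+\max\{v\cdot y+ta_v:\ v\text{ a vertex of }Q(x)\}\qquad\text{for }x+y\in V_x .
\end{equation}
We take $V_x$ so small that it embeds in $M$. By \eqref{eq:equiv}, $\Psi_t-\Psi$ is a function on $M$. It vanishes at distance greater than $1$ from the image of $G_0$, hence outside a compact set. We cover this set by finitely many balls $V_x$, and take $|t|$ small enough for all of them.

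Define a partition $E^t$ by assigning the set $\{\nabla\Psi_t=p_G\}$ to the phase of $G$. By \eqref{eq:equiv} it is a partition of $M$. It is a competitor for $E$ in a fixed open set $U$, and $d(E,E^t)\to0$ as $t\to0$. Let $\Sigma^t$ be the set where $\Psi_t$ is not differentiable, and let $\sigma$ be the length of the jump of $\nabla\Psi_t$ across it. Then
\[
\Delta\Psi_t=\sigma\,\cH\llcorner\Sigma^t,\qquad\Delta\Psi=\cH\llcorner\Sigma ,
\]
and $\Delta(\Psi_t-\Psi)$ has total mass zero on $M$. The interface of $E^t$ lies in $\Sigma^t$, so
\begin{equation}\label{eq:gain}
P(E^t;U)-P(E;U)\le\int_{\Sigma^t\cap U}(1-\sigma)\,d\cH .
\end{equation}

\emph{Step 2: the new interfaces.} For vertices $u\ne w$ of $Q(x)$, let the \emph{wall} $W_t(u,w)$ be the set of $y\in\R^n$ for which the maximum in \eqref{eq:local} is attained exactly at $u$ and $w$. In $V_x$, the set $\Sigma^t$ is the union of the sets $x+W_t(u,w)$ up to an $\cH$-null set, and $\sigma=|u-w|$ on them. So only non-adjacent pairs contribute to \eqref{eq:gain}.

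Let $u,w$ be non-adjacent, and let $Q'$ be the smallest face of $Q(x)$ containing them. It is not a simplex, so its dimension $d'$ is at least $d$. The midpoint $m=\frac12(u+w)$ lies in the relative interior of $Q'$. On the wall we have $(v-m)\cdot y\le|t|$ for every vertex $v$ of $Q'$. Hence the component of $y$ parallel to $Q'$ has length at most $C|t|$. The wall also lies in a hyperplane orthogonal to $u-w$, so its area in $V_x$ is at most $C|t|^{d'-1}$.

The walls with $d'>d$ therefore contribute at most $C|t|^d$ to \eqref{eq:gain}. By Remark~\ref{rem:diag}, those with $d'=d$ have $\sigma>1$, unless $u$ and $w$ are the apexes of an icosahedral bipyramid.

\medskip
\emph{Step 3: the case in which no $Q(x)$ is an icosahedral bipyramid.} Choose $x_0$ such that $Q=Q(x_0)$ has dimension $d$ and is not a simplex. Choose non-adjacent vertices $u,w$ of $Q$, let $G_0$ be the grain with slope $u$, and take $t>0$.

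We claim that $W_1(u',w')\ne\emptyset$ for some non-adjacent vertices $u',w'$ of $Q$. Suppose first that $u$ is the only marked vertex of $Q$. Take $y$ exposing the vertex $w$, scaled so that $(w-u)\cdot y=1$. Then $y\in W_1(u,w)$. If instead there are several marked vertices, take $y$ exposing an edge $u'w'$ of their convex hull. A small positive multiple of $y$ lies in $W_1(u',w')$, and the marked vertices $u',w'$ are not adjacent in $Q$. This proves the claim.

A nonempty wall is relatively open in a hyperplane and invariant in the $n-d$ directions orthogonal to $Q$. Since $W_t=tW_1$, the area of our wall in $V_{x_0}$ is at least $ct^{d-1}$. By \eqref{eq:gain} and Step~2,
\[
P(E^t;U)-P(E;U)\le-c't^{d-1}+Ct^d<0
\]
for small $t>0$. This contradicts local minimality.

\medskip
\emph{Step 4: the case in which some $Q=Q(x_0)$ is an icosahedral bipyramid.} Now $d=4$. Write the apexes of $Q$ as $m_0\pm he$, with $|e|=1$ and $h>0$. Let $G_0$ be the grain with slope $m_0+he$, and take $t=-s<0$.

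We first check that the exceptional walls of Step~2 are empty. Let $Q'$ be any icosahedral bipyramid among the polytopes $Q(x)$, with apexes $u,w$ and center $m$. Each of the $20$ triangles of its icosahedron has at most one marked vertex, and each vertex lies in $5$ triangles. So at most $4$ of the $12$ vertices are marked, and there are opposite unmarked vertices $v,v'$. For every $y$,
\[
\max\{v\cdot y,\,v'\cdot y\}\ge m\cdot y\ge\tfrac12\big((u\cdot y-sa_u)+(w\cdot y-sa_w)\big).
\]
Hence $W_{-s}(u,w)=\emptyset$, and Step~2 gives
\begin{equation}\label{eq:s4}
P(E^{-s};U)\le P(E;U)+Cs^4 .
\end{equation}

The twelve vertices of the icosahedron of $Q$ are adjacent to a marked apex, so they are unmarked. Consider the points $y=\frac{s}{2h}e+z$ with $z$ orthogonal to $Q$; they form an $(n-4)$-plane. There $(v-m_0)\cdot y-sa_v$ equals $0$ at these twelve vertices, and is at most $-s/2$ at the two apexes. So in every ball of radius $cs$ centered at such a point $x_0+y$ and contained in $V_{x_0}$, the partition $E^{-s}$ is a translate of one fixed conical partition. The grains of this cone are the normal cones of the icosahedron, multiplied by $\R^{n-3}$.

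In this cone twelve grains meet along an $(n-3)$-plane, which violates (P3). By Theorem~\ref{thm:reg} and scaling, the cone has a competitor in $B_1$ whose area is smaller by some $\gamma>0$. We insert rescaled copies of this competitor in at least $c's^{4-n}$ disjoint balls as above. This lowers the area by at least $c's^{4-n}\gamma(cs)^{n-1}=c''s^3$. By \eqref{eq:s4}, the resulting partitions have less area than $E$ for small $s$. They converge to $E$ in $L^1$, which is again a contradiction.
\end{proof}

\section{Columnar partitions locally minimize area}\label{sec:converse}

\begin{prop}\label{prop:converse}
Let $E$ be a columnar partition of $M$ whose lift is invariant under a lattice of rank $n$. Then $E$ is a local minimizer.
\end{prop}

\begin{proof}
Let $\Psi$ be given by Proposition~\ref{prop:pot}. Every $Q(x)$ is a point, a segment or a triangle. By periodicity there is $\rho\in(0,1)$, smaller than the injectivity radius of $M$, such that the grains meeting any ball of radius $\rho$ have a common point in their closures. These grains belong to different phases, and their slopes are at mutual distance $1$.

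Fix an open set $U$ with compact closure and a compact set $K\subset U$. All partitions below agree with $E$ outside $K$, and $P$ stands for $P(\cdot\,;U)$. The constants will not depend on $U$ or $K$.

\medskip
\emph{Step 1: if $F_i\subset\{\dist(\cdot,E_i)<\rho/2\}$ for all $i$, then $P(F)\ge P(E)$.} For $x\in F_i$ there is exactly one grain $G$ of $E_i$ with $\dist(x,G)<\rho/2$. Put $p(x)=p_G$. In a ball of radius $\rho/2$, the field $p$ is constant on each phase of $F$ and its jumps have length $1$. Hence $\dv p\le P(F;\cdot)$ as measures. By \eqref{eq:equiv}, $p-\nabla\Psi$ is a field on $M$, and it vanishes outside $K$. Therefore
\[
P(F)\ge(\dv p)(U)=(\Delta\Psi)(U)=P(E).
\]

\emph{Step 2: there is $C_0$ such that $P(F)\ge P(E)-C_0\,d(E,F)$ for all $F$.} In a ball of radius $\rho$, choose a grain $G'$ meeting it. Put $\xi_i=p_G-p_{G'}$ if a grain $G$ of $E_i$ meets the ball, and $\xi_i=0$ otherwise. Gluing these constants by a periodic partition of unity gives smooth fields $\xi_i$ with bounded divergence. They satisfy $|\xi_j-\xi_i|\le1$ everywhere, and $\xi_j-\xi_i=\nu_{ij}$ on the interface between $E_i$ and $E_j$. So
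\[
P(F)\ge\sum_{i<j}\int_{\partial^*F_i\cap\partial^*F_j\cap U}(\xi_j-\xi_i)\cdot\nu_{ij}
=P(E)-\sum_i\int(\mathbf 1_{F_i}-\mathbf 1_{E_i})\dv\xi_i .
\]

\emph{Step 3: penalization.} Let $L,\delta>0$, and let $F'$ minimize
\[
P(F)+L\int_M\big(d(E,F;B_1(x))-\delta\big)_+\,dx .
\]
If $\sup_xd(E,F;B_1(x))<\delta$, then $P(F)\ge P(F')$. So it is enough to choose $L$ and $\delta$ such that Step~1 applies to $F'$.

Let $s=d(E,F';B_1(x_0))$ be the maximum of $x\mapsto d(E,F';B_1(x))$. Then $d(E,F';B_4(x_0))\le Cs$. By the coarea formula we can choose $r\in(3,4)$ such that $E$ and $F'$ differ on a part of $\partial B_r(x_0)$ of area at most $Cs$. Let $F''$ equal $E$ in $B_r(x_0)$ and $F'$ outside, and let $F'''$ equal $F'$ in $B_r(x_0)$ and $E$ outside. Then
\[
P(F'')+P(F''')\le P(F')+P(E)+Cs .
\]
Step~2 for $F'''$ gives $P(F'')\le P(F')+C_1s$, with $C_1$ independent of $L$ and $\delta$. On the other hand, passing from $F'$ to $F''$ lowers the penalty by at least
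\[
L\int_{B_2(x_0)}\big(d(E,F';B_1(x))-\delta\big)\,dx\ge L\big(|B_1|s-|B_2|\delta\big).
\]
Fix $L=2C_1/|B_1|$. The minimality of $F'$ yields $s\le2|B_2|\delta/|B_1|$.

Suppose that some $x\in\spt F'_i$ has $\dist(x,E_i)\ge\rho/2$. Then $F'_i\cap B_{\rho/2}(x)\subset K$, so any part of this set may be given to another phase. The penalty is Lipschitz with respect to $d$, with constant $L|B_1|$. Lemma~\ref{lem:density} then bounds $s$ from below by a positive constant independent of $\delta$. For small $\delta$ this is impossible, so Step~1 applies to $F'$.
\end{proof}

\section{Classification of local minimizers}\label{sec:class}

\subsection{Flat tori}

\begin{teo}\label{thm:torus}
A partition of a flat torus of dimension $n\ge2$ is a local minimizer if and only if it is columnar. If $n=3$, every stable Plateau partition is columnar.
\end{teo}

\begin{proof}
Columnar partitions are local minimizers by Proposition~\ref{prop:converse}. Conversely, a local minimizer is a stable Plateau partition by Theorem~\ref{thm:reg}. Any stable Plateau partition of a torus is flat, by \eqref{eq:stab} with $\varphi=1$.

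We apply Lemma~\ref{lem:split} to the lift, with $B=\Theta(M)/|M|$. Condition (a) follows from periodicity, and (b) from the identity $|M|\,e\cdot Be=\int_\Sigma(\nu\cdot e)^2$. Every $Q(x)$ is a simplex: this is Proposition~\ref{prop:simplex} for local minimizers, and Proposition~\ref{prop:pot}(iv) for $n=3$. So the partition is columnar.
\end{proof}

According as the rank of $B$ is $0$, $1$ or $2$, there is a single grain, the grains are parallel slabs, or they are cylinders over hexagons with angles $\frac23\pi$.

\begin{rem}\label{rem:chain}
Let $E$ be any partition of a flat torus and let $\eps>0$. Then a columnar partition can be reached from $E$ by finitely many steps, each of $L^1$-length less than $\eps$, none of which increases the area. Indeed, take a sequence minimizing the area among the partitions reachable in this way. A subsequence converges in $L^1$. By lower semicontinuity its limit is reachable and has least area among reachable partitions, so it is a local minimizer.
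\end{rem}

\begin{rem}
Let $E$ be an $L^1$-local minimizer of the relative area in a rectangular box, with no boundary condition. Reflecting it gives a partition of a torus made of $2^n$ boxes. This is a local minimizer, as one sees by comparing areas box by box. So $E$ is the restriction of a columnar partition.
\end{rem}

\subsection{Euclidean space}

\begin{teo}\label{thm:random}
Let $E$ be a random partition of $\R^n$ whose law is invariant under translations and which is almost surely a local minimizer. Then $E$ is almost surely columnar.
\end{teo}

\begin{proof}
The sets $\X_\delta$ are invariant under translations. By conditioning, we may assume that $E\in\X_\delta$ almost surely for a fixed $\delta$. The quantities below are measurable by Lemma~\ref{lem:compact}.

For $R\ge1$, choose $\varphi$ in \eqref{eq:stab} equal to $1$ on $B_{2R}$, supported in $B_{3R}$, and with $|\nabla\varphi|\le2/R$. By (P2) we get $\int_{\Sigma_1\cap B_{2R}}|A|^2\le CR^{n-2}$. Invariance and Fubini's theorem give
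\[
|B_R|\;\mathbb E\int_{\Sigma_1\cap B_1}|A|^2=\mathbb E\int_{B_R}\Big(\int_{\Sigma_1\cap B_1(x)}|A|^2\Big)dx\le C|B_1|R^{n-2}.
\]
Letting $R\to\infty$ shows that $E$ is almost surely flat.

Let $B$ be the conditional expectation of the bounded random matrix $\Theta(B_1)/|B_1|$ given the invariant $\sigma$-algebra. By the mean ergodic theorem, $R^{-n}\Theta(RK)\to|K|B$ in $L^2$ for every cube $K$. Along a subsequence the convergence is almost sure for all rational cubes. This gives condition (a) of Lemma~\ref{lem:split}. The orthogonal projection $\Pi$ onto $\ker B$ is invariant, so for every $x$
\[
\mathbb E\int_{\Sigma\cap B_1(x)}|\Pi\nu|^2=\mathbb E\tr\big(\Pi\,\Theta(B_1(x))\big)=|B_1|\,\mathbb E\tr(\Pi B)=0 .
\]
This gives (b). Hence almost surely $E=E'\times\R^{n-k}$, where $E'$ is a partition of $\R^k$ with bounded grains. It remains to exclude $k\ge3$.

The partition $E'$ is a local minimizer. Indeed, suppose that a competitor $F'$, sufficiently close to $E'$ in all unit balls, lowers the area by $\gamma>0$. Use $F'\times\R^{n-k}$ in $\R^k\times[0,l]^{n-k}$, and $E$ elsewhere. This lowers the area of $E$ by at least $\gamma l^{n-k}-Cl^{n-k-1}$, which for large $l$ contradicts $E\in\X_\delta$. So if $k\ge3$, Proposition~\ref{prop:simplex} applies to $E'$ and every $Q(x)$ is a simplex. This contradicts Lemma~\ref{lem:split}.
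\end{proof}

\begin{teo}\label{thm:density}
Let $E$ be a local minimizer in $\R^n$.
\begin{enumerate}
\item[(i)] For all $\eps,\rho>0$, the set of points $x$ such that $d(E,F;B_\rho(x))\ge\eps$ for every columnar $F$ has density zero.
\item[(ii)] If $n\ge3$, then for every $D>0$ the union of the grains of diameter at most $D$ has density zero.
\end{enumerate}
\end{teo}

\begin{proof}
Let $E\in\X_\delta$, and let $\mathcal C\subset\X_\delta$ be a closed set with no columnar element. We claim that $S=\{x:E-x\in\mathcal C\}$ has density zero. Otherwise $|S\cap B_{R_j}(z_j)|\ge c|B_{R_j}|$ for some $z_j$ and $R_j\to\infty$. Consider the law of $E-x$ with $x$ uniformly distributed in $B_{R_j}(z_j)$. By Lemma~\ref{lem:compact}, a subsequence of these laws converges to a probability measure on $\X_\delta$. The limit is translation invariant and gives mass at least $c$ to the closed set $\mathcal C$. This contradicts Theorem~\ref{thm:random}.

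For (i), let $\mathcal C$ consist of the elements of $\X_\delta$ at distance at least $\eps$ in $B_\rho$ from all columnar partitions.

For (ii), let $\mathcal C$ be the closure of the set of elements of $\X_\delta$ in which the origin lies in a grain of diameter at most $D$. Suppose that such partitions $F^k$, with grains $G_k\ni0$, converge to a columnar $F$. By \eqref{eq:dens} we have $|G_k|\ge c$. So there are $\tau>0$ and points $x_k\in G_k$ with $\dist(x_k,\Sigma(F))\ge\tau$. Since $n\ge3$, $F$ is invariant in some direction. The segment of length $2D$ issuing from $x_k$ in that direction lies in the compact set
\[
\overline B_{3D}\cap\{\dist(\cdot,\Sigma(F))\ge\tau\}.
\]
By Lemma~\ref{lem:compact}(ii), for large $k$ the segment misses $\Sigma(F^k)$, so it lies in $G_k$. This contradicts the bound on the diameter. Hence $\mathcal C$ has no columnar element, and the claim applies.
\end{proof}

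\section{A stable foam that is not a local minimizer}\label{sec:example}

Let $\Lambda_0$ be the root lattice $D_4$, scaled so that its shortest nonzero vectors have length $1$. Its Voronoi cells are regular $24$-cells, and its Delaunay cells are regular cross-polytopes with unit edges \cite{CS}. Let $E$ be the partition of $M=\R^4/3\Lambda_0$ into the $81$ Voronoi cells, each regarded as a phase.

\begin{teo}\label{thm:example}
The partition $E$ is a flat Plateau partition with the following properties.
\begin{enumerate}
\item[(i)] $P(f(E))\ge P(E)$ for every bi-Lipschitz homeomorphism $f$ of $M$ homotopic to the identity. In particular $E$ is stable.
\item[(ii)] $E$ is minimizing in all sufficiently small balls.
\item[(iii)] For small $t>0$ there are partitions $E^t$, converging to $E$ in $L^1$ as $t\to0$, with
\[
P(E^t)=P(E)-48(2-\sqrt2)\,t^3 .
\]
\end{enumerate}
\end{teo}

\begin{proof}
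The potential is $\Psi(x)=\max_{p\in\Lambda_0}(p\cdot x-\frac12|p|^2)$, and the polytopes $Q(x)$ are the Delaunay cells and their faces. Proper faces of a cross-polytope are regular simplices. So $E$ is a flat Plateau partition, and $\Sigma_4$ is the finite set of its vertices.

(i) Lift $f$ to $\R^4$, so that $f-{\rm id}$ is periodic, and put $p=\nabla\Psi\circ f^{-1}$. The jumps of $p$ have length $1$ and lie on $f(\Sigma)$, and $p-\nabla\Psi$ is periodic. We conclude as in Step~1 of Proposition~\ref{prop:converse}.

(ii) Brakke \cite{Bra} proved that the cone over the two-skeleton of the four-dimensional cube has least area among the hypersurfaces separating its eight facets. In any small ball, $E$ coincides with a piece of this cone, and different grains belong to different phases.

(iii) Let $E^t$ be obtained by enlarging one cell, as in Step~1 of Proposition~\ref{prop:simplex}. A new wall appears at each of its $24$ vertices, and nowhere else. Center the corresponding cross-polytope so that its vertices are $\pm e_a/\sqrt2$, with $e_1/\sqrt2$ marked. The new wall is
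\[
\{y_1=-t/\sqrt2,\ \ |y_a|<t/\sqrt2\ \text{ for }a=2,3,4\}.
\]
It has area $2\sqrt2\,t^3$, and $\sigma=\sqrt2$ on it. All walls separate different phases, so \eqref{eq:gain} is an equality. Its right side is $24\cdot2\sqrt2\,(1-\sqrt2)\,t^3$.
\end{proof}

\appendix
\section{Tools used in the proofs}\label{sec:tools}

\subsection*{A density estimate}

The next lemma is a simple form of the infiltration lemma, see \cite[Chapter 30]{Mag}. We write $\spt E_i$ for the set of points $x$ with $|E_i\cap B_r(x)|>0$ for all $r>0$.

\begin{lemma}\label{lem:density}
For $L\ge0$ there are $c,r_1>0$, depending on $n,N,L$, with the following property. Let $E$ be a partition, $x\in\spt E_i$ and $r_0\le r_1$. Assume that
\[
P(E;B_{r_0}(x))\le P(F;B_{r_0}(x))+L\,d(E,F)
\]
whenever $F$ is obtained by giving $E_i\cap B_r(x)$, with $r<r_0$, to another phase. Then $|E_i\cap B_r(x)|\ge cr^n$ for $r\le r_0$.
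\end{lemma}

\begin{proof}
Let $m(r)=|E_i\cap B_r(x)|>0$. For almost every $r$, give $E_i\cap B_r(x)$ to the phase with which it has the largest interface in the ball. This removes area at least $P(E_i;B_r(x))/N$ and adds area at most $m'(r)$. Hence $P(E_i;B_r(x))\le N(m'+2Lm)$. The isoperimetric inequality gives
\[
c_n\,m^{(n-1)/n}\le(N+1)m'+2NL\,m .
\]
For $r\le r_1$ the last term is absorbed on the left. So $(m^{1/n})'$ is bounded below by a positive constant.
\end{proof}

\subsection*{Cut-off functions}

\begin{lemma}\label{lem:cap}
Let $E$ be a Plateau partition and let $K\subset M$ be compact. There are $\zeta_k\in C_c^\infty(M;[0,1])$, equal to $1$ near $Z\cap K$, such that $\int_\Sigma(\zeta_k^2+|\nabla\zeta_k|^2)\to0$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be small. Cover $\Sigma_4\cap K$ by finitely many open balls $B_{r_j}(x_j)$ with $\sum_jr_j^{n-3}<\eps$. Let $\zeta'$ be the maximum of the functions equal to $1$ on $B_{r_j}(x_j)$, equal to $0$ outside $B_{2r_j}(x_j)$, and radially affine in between. Near any point its Lipschitz constant is at most $\max_jr_j^{-1}\mathbf 1_{B_{3r_j}(x_j)}$. By (P2), the square of this bound has integral at most $C\eps$ on $\Sigma$.

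The part $K'$ of $Z\cap K$ outside these balls is a compact subset of the $C^1$ manifold $\Sigma_3$. It is covered by $C'r^{3-n}$ balls of radius $r$, so (P2) gives
\[
\cH(\Sigma\cap\{\dist(\cdot,K')<r\})\le C''r^2 .
\]
Let $\zeta''$ equal $1$ where $\dist(\cdot,K')\le\tau^2$, equal $0$ where $\dist(\cdot,K')\ge\tau$, and be affine in $\log\dist(\cdot,K')$ in between. Summing over dyadic distances, the square of its local Lipschitz constant has integral $O(1/|\log\tau|)$ on $\Sigma$. This is less than $\eps$ for small $\tau$. The supports of $\zeta'$ and $\zeta''$ then meet $\Sigma$ in a set of area at most $C\eps$. Mollifying $\max\{\zeta',\zeta''\}$ at a sufficiently small scale gives the required function.
\end{proof}

\end{document}
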